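\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{theor}{Theorem}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\zf}{\mathfrak{z}}
\DeclareMathOperator{\GA}{GA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\df}{def}
\renewcommand{\leq}{\leqslant}
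\renewcommand{\geq}{\geqslant}

\title{Generating rows and the Abhyankar--Sathaye problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\begin{abstract}
In the range where cohomotopy groups exist, orbits of unimodular rows behave as topology predicts. We study the non-linear counterpart of this principle, in which rows generate an algebra and the group of polynomial automorphisms acts on them. We prove that over a field of characteristic zero every closed embedding $\A^d\to\A^q$ with $q\geq\frac32d+3$ is linear in suitable coordinates; the classical bound is $q\geq 2d+2$. We also prove that over any infinite field every closed embedding $\A^d\to\A^q$ of codimension at least three becomes linear in suitable coordinates of $\A^{q+2}$, however large $d$ is.
\end{abstract}

\section{Introduction}

\subsection*{Some history}

\paragraph*{Unimodular rows.} Let $A$ be a smooth algebra of dimension $d$ over a field. For $n\geq d+2$, general position shows that the unimodular rows of length $n$ over $A$ form a single orbit under the elementary group. For smaller $n$, homotopy takes over. Fasel proved that for $n\geq3$ the orbits are the naive $\A^1$-homotopy classes \cite[Theorem 2.1]{Fas}. When $d\leq 2n-4$ they form a group, constructed by van der Kallen \cite{vdK}, and Lerbet showed that this group is the motivic cohomotopy group $[\Spec A,\A^n\setminus0]_{\A^1}$ \cite{Ler}. Thus the topological picture remains accurate up to about twice the dimension that general position can reach.

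\paragraph*{Generating rows.} A unimodular row generates $A$ as a \emph{module}. The rows that generate $A$ as an \emph{algebra} are the closed embeddings of $\Spec A$ in affine space, and the group acting on them is the group of polynomial automorphisms. The two ranges above occur here too, with $n=q-d$ the codimension of an embedding in $\A^q$. For $n\geq d+2$ and an infinite base field there is a single orbit, by work of Craighero, Jelonek, Kaliman, Nori and Srinivas \cite{Cra,Jel,Kal,Sri}. The range $d\leq2n-4$ is the one in which Haefliger classified embeddings of closed manifolds by equivariant cohomotopy \cite{Hae}.

One may therefore ask whether homotopy controls this non-linear orbit problem as well. The basic test is a polynomial ring. All embeddings of $\A^d$ are naively $\A^1$-homotopic, through embeddings, to linear ones (Lemma \ref{alexander}), so homotopy predicts a single orbit.

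\paragraph*{The Abhyankar--Sathaye problem.} A closed embedding $\A^d\to\A^q$ is \emph{rectifiable} if some automorphism of $\A^q$ turns it into $y\mapsto(y,0)$. The Abhyankar--Sathaye embedding problem asks when this is the case. Lines in the plane are rectifiable in characteristic zero \cite{AM,Suz}, and the results just quoted settle the case $q\geq2d+2$. In small codimension there are counterexamples: lines in the plane in positive characteristic \cite{Nag}, and knotted lines in $\A^3_{\mathbb R}$ \cite{Sha}.

To our knowledge, the bound $2d+2$ has not been lowered for any $d\geq2$ since it was found in the 1980s. The nearest result we know for $q=2d+1$ is that of Das \cite{Das}, who showed that over $\overline{\mathbb F}_p$ the image is a complete intersection, a necessary condition for rectifiability.

\paragraph*{The rectification theorems.} Our main result replaces the slope $2$ by the slope $3/2$ that topology suggests.

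\begin{theor}[Theorem \ref{main}]
Let $k$ be a field of characteristic zero and let $d\geq1$. If $2q\geq3d+6$, then every closed embedding $\A^d_k\to\A^q_k$ is rectifiable.
\end{theor}

This covers $q=2d+1$ for all $d\geq4$ and $q=2d$ for all $d\geq6$. In terms of the codimension, the hypothesis reads $d\leq2n-6$.

It is classical that an embedding of $\A^d$ becomes rectifiable once $d$ zero coordinates are appended to it, or once the target has dimension $2d+2$. We show that a bounded number of coordinates is enough.

\begin{theor}[Theorem \ref{stable}]
Let $k$ be an infinite field and let $f:\A^d_k\to\A^q_k$ be a closed embedding with $q\geq d+3$. Then $(f,0,0):\A^d_k\to\A^{q+2}_k$ is rectifiable.
\end{theor}

In particular four extra coordinates always suffice, even for hypersurfaces. Only the target is enlarged here. This is a different operation from the one in the stable coordinate conjecture, which was recently disproved \cite{OAI}.

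\begin{rema}
We do not reach the last two values $d=2n-5$ and $d=2n-4$ of the range of van der Kallen and Haefliger. Nor do we claim that the rectifying automorphisms are tame.
\end{rema}

\subsection*{Structure of the proofs}

Homotopy theory suggests the statements, but the proofs use only commutative algebra, recalled in Section \ref{facts}. There are three steps.
\begin{itemize}
\item In Section \ref{generic}, we run the classical argument for $q\geq2d+2$, which replaces the entries of one row by those of another, one at a time. In codimension $n$ it still works away from a closed subset of codimension $n-1$, and this subset can be moved.
\item In Section \ref{stabilisation}, we apply this to the homotopy from $f$ to its linear part. Suslin's monic polynomial lemma makes the bad subsets finite over $\A^d$, and Quillen's patching argument lets us follow the homotopy along a partition of unity \cite{Qui,Sus}. A partition of unity consists of functions on the source, on which an automorphism of the target cannot depend. The two extra coordinates solve this problem: one holds the time, which now varies from point to point, and the other holds the function being inverted. Extra variables play a related part in proofs of stable tameness \cite{Smi,BEW}.
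\item In Section \ref{unstable}, we dispense with the extra coordinates. Three entries of $f$ form a twisted unimodular row on the double locus of the remaining entries. We use this row to find a function $u$ that is a coordinate on both source and target, and such that one entry of $f$ is redundant where $u\neq0$ and another is redundant where $u\neq1$. The previous step applies over each of these open subsets of the $u$-line, and we patch.
\end{itemize}

\section{Some notations and facts of commutative algebra}\label{facts}

\paragraph*{General notations.} Rings are commutative and $k$ is an infinite field. If $K/k$ is a field extension and $R$ is a $k$-algebra, we put $R_K=R\otimes_kK$. A \emph{geometric point} of an affine scheme over a field is a point with values in an algebraically closed extension $\Omega$ of that field. The unit ideal has infinite height.

\paragraph*{Generating rows.} Let $\GA_p(R)$ be the group of automorphisms of the $R$-scheme $\A^p_R$. Its elements are $p$-tuples of polynomials in $R[z_1,\ldots,z_p]$, so it acts by evaluation on $A^p$ for every $R$-algebra $A$. We write $g\sim g'$ for rows in the same orbit.

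\begin{defi}
A row $g\in A^p$ is \emph{generating} over $R$ if $R[g_1,\ldots,g_p]=A$. If $A=R[y_1,\ldots,y_m]$, then $g$ is \emph{rectifiable} over $R$ if $g\sim(y_1,\ldots,y_m,0,\ldots,0)$.
\end{defi}

Rectifiability does not depend on the choice of the variables $y$. A \emph{shear} is an automorphism that adds to one coordinate a polynomial in the others. Shears show that
\begin{equation}\label{spare}
(g,a)\sim(g,a')\quad\text{for every generating row $g$ and all }a,a'\in A.
\end{equation}

\begin{rema}
A row $v\in R^p$ is unimodular if and only if $yv$ is a generating row of $R[y]$. Taking linear parts, one sees that $yv$ is rectifiable if and only if $v$ can be completed to an invertible matrix.
\end{rema}

\begin{lem}\label{special}
Let $R$ be a $k$-algebra and let $K=k(\Lambda)$, where $\Lambda$ is a finite family of indeterminates. A row of elements of $R[y_1,\ldots,y_m]$ that is rectifiable over $R_K$ is rectifiable over $R$.
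\end{lem}

\begin{proof}
A rectifying automorphism and its inverse are defined over the subring $R\otimes_kk[\Lambda][1/\Delta]$ of $R_K$ for some non-zero $\Delta\in k[\Lambda]$. Evaluate at a $k$-point where $\Delta$ does not vanish.
\end{proof}

\paragraph*{Homotopies and patching.} The next lemma is the algebraic Alexander trick.

\begin{lem}\label{alexander}
Let $R$ be a principal ideal domain and let $g$ be a generating row of $R[y]=R[y_1,\ldots,y_m]$ with $g(0)=0$. Then $g_t=t^{-1}g(ty)$ is a generating row of $R[t][y]$ over $R[t]$. Its value at $t=1$ is $g$, and its value at $t=0$ is rectifiable.
\end{lem}

\begin{proof}
Write $y=H(g)$, where $H$ is a row of polynomials. Then $H(0)=0$, so $H_t(z)=t^{-1}H(tz)$ has coefficients in $R[t]$, and $y=H_t(g_t)$. At $t=0$ we get a linear map $R^m\to R^p$ with a left inverse. Its cokernel is free, so a linear automorphism carries it to the standard inclusion.
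\end{proof}

The next two statements are forms of Quillen's patching argument \cite{Qui}, which Bass, Connell and Wright carried over to polynomial automorphisms \cite{BCW}.

\begin{lem}\label{quillen}
Let $S$ be a domain, $w\in S$ a non-zero element, and $\Phi(t)\in\GA_p(S[1/w][t])$. For all large $N$, the automorphism $\Phi(t+w^Ns)\circ\Phi(t)^{-1}$ belongs to $\GA_p(S[t,s])$.
\end{lem}

\begin{proof}
The automorphism $\Phi(t+s)\circ\Phi(t)^{-1}$ and its inverse are congruent to the identity modulo $s$. Substituting $w^Ns$ for $s$ therefore clears all their denominators when $N$ is large. The two resulting endomorphisms over $S[t,s]$ are mutually inverse because $S\subseteq S[1/w]$.
\end{proof}

\begin{prop}\label{locglob}
Let $R$ be a principal ideal domain and let $e,e'\in R$ be non-zero and comaximal. A generating row $g$ of $R[y_1,\ldots,y_m]$ that is rectifiable over $R[1/e]$ and over $R[1/e']$ is rectifiable over $R$.
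\end{prop}

\begin{proof}
After a translation, $g(0)=0$. Write $g=\varphi(y,0)$ with $\varphi\in\GA_p(R[1/e])$. Since $\varphi$ fixes the origin, $\Phi(t):z\mapsto t^{-1}\varphi(tz)$ is an automorphism over $R[1/e][t]$, and it sends $(y,0)$ to $g_t$. By Lemma \ref{quillen}, we have $g_t\sim g_{t+e^Ns}$ over $R[t,s]$ for large $N$. The same holds for $e'$. Write $1=e^N\sigma+e'^N\sigma'$ with $\sigma,\sigma'\in R$. Specialising $t$ and $s$, we see that the values of $g_t$ at $t=0$, $t=e^N\sigma$ and $t=1$ lie in the same orbit over $R$. Lemma \ref{alexander} concludes.
\end{proof}

\paragraph*{Monic polynomials.} We need Suslin's lemma in the following form.

\begin{lem}\label{monic}
Let $R$ be a Noetherian ring of dimension at most $1$ and let $\bb$ be an ideal of height at least $2$ in $R[y_1,\ldots,y_m,t]$. There are positive integers $N_i$ such that, with $x_i=y_i-t^{N_i}$, the ideal $\bb$ contains an element of $R[x_1,\ldots,x_m][t]$ that is monic in $t$.
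\end{lem}

\begin{proof}
For an ideal of a polynomial ring in one variable over a Noetherian ring, the ideal of leading coefficients has height at least that of the given ideal \cite[Chapter III, \S3]{Lam}. Applying this $m+1$ times, we reach the unit ideal of $R$. Hence $\bb$ contains a polynomial $F$ with leading coefficient $1$ for the lexicographic order $y_1>\cdots>y_m>t$. Take $D>\deg F$ and $N_i=D^{m+1-i}$.
\end{proof}

\paragraph*{Conductors.} Let $P\subseteq A$ be a finite extension of finitely generated algebras over a field. Its \emph{conductor} is $\cf=\Ann_P(A/P)$, an ideal of both $P$ and $A$. For a geometric point $P\to\Omega$, the vector space $(A/P)\otimes_P\Omega$ is the quotient of the algebra $A\otimes_P\Omega$ by the constants. By Nakayama's lemma, $V(\cf)\subseteq\Spec A$ is therefore the union of the fibres of length at least $2$. Likewise, for $a_1,\ldots,a_r\in A$, the $P$-module $A/P[a_1,\ldots,a_r]$ is supported at exactly those points where the $a_i$ fail to generate $A\otimes_P\Omega$.

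\paragraph*{Counting conditions.} It is convenient to express general position through transcendence degrees. Let $\Omega/k$ be a field extension and let $\Lambda$ be a finite family in $\Omega$, algebraically independent over $k$. For a subfield $F\supseteq k$ of finite transcendence degree, define the \emph{defect}
\[
\df(\Lambda/F)=|\Lambda|-\trdeg_FF(\Lambda).
\]

\begin{lem}\label{defect}
The defect has the following properties.
\begin{enumerate}
\item $\df(\Lambda/F)=\trdeg_kF-\trdeg_{k(\Lambda)}F(\Lambda)$. In particular $\df(\Lambda/F)\leq\trdeg_kF$.
\item If $F\subseteq F'$, then $\df(\Lambda/F)\geq\df(\Lambda/F')-\trdeg_FF'$.
\item If $\Lambda_1,\ldots,\Lambda_r$ are disjoint subfamilies of $\Lambda$, then $\df(\Lambda/F)\geq\sum_i\df(\Lambda_i/F)$.
\item If $\Lambda$ satisfies $c$ independent affine-linear equations over $F$, then $\df(\Lambda/F)\geq c$.
\end{enumerate}
\end{lem}

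\begin{proof}
For (1), compute $\trdeg_kF(\Lambda)$ through $F$ and through $k(\Lambda)$. For (2), use the tower $F\subseteq F'\subseteq F'(\Lambda)$. Item (3) is the subadditivity of the transcendence degree. In (4), $c$ members of $\Lambda$ are expressed in terms of the others.
\end{proof}

We also use two standard facts about valuations. If a finitely generated extension of domains $P\subseteq A$ is not finite, some valuation of the fraction field of $A$ is non-negative on $P$ but not on $A$. If a valuation of a field of transcendence degree $r$ over $k$ is non-trivial, and trivial on $k$, its residue field has transcendence degree at most $r-1$ over $k$.

\section{Generic projections}\label{generic}

Let $S$ be a finitely generated domain over $k$ and let $A=S[y_1,\ldots,y_m]$. Let $g$ and $h$ be two generating rows of $A$ over $S$, of length $p=m+n$. Let $K$ be a finitely generated purely transcendental extension of $k$, and let $\Lambda$ be a $p\times p$ matrix over $K$ whose entries are algebraically independent over $k$. For a geometric point $\xi:A_K\to\Omega$, we denote by $k(\xi)$ the subfield of $\Omega$ generated by $\xi(A)$.

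\begin{prop}\label{chain}
Assume that $p>\dim A$. There is an ideal $\bb\subseteq A_K$ with the following properties.
\begin{enumerate}
\item Every geometric point $\xi$ of $V(\bb)$ satisfies $\df(\Lambda/k(\xi))\geq n-1$. In particular $\bb$ has height at least $n-1$.
\item Let $a_1,\ldots,a_r\in\bb$ be not all zero, let $c=(c_1,\ldots,c_r)$ and $w$ be indeterminates, and put $a=\sum c_ja_j$. There is $\Phi\in\GA_p(S_K[c,w^{\pm1}])$ such that $\Phi|_{w=a}$ sends $h$ to $g$ in $A_K[c][1/a]^p$.
\end{enumerate}
\end{prop}

\begin{proof}
View the rows of $\Lambda$ as linear forms $\ell_1,\ldots,\ell_p$. For $1\leq i\leq p$, put
\[
\mu_i=\bigl(\ell_1(g),\ldots,\ell_{i-1}(g),\ell_{i+1}(h),\ldots,\ell_p(h)\bigr),\qquad P_i=S_K[\mu_i]\subseteq A_K.
\]

\emph{The extension $P_i\subseteq A_K$ is finite.} Otherwise, let $\nu$ be a valuation that is non-negative on $P_i$ but not on $A_K$. It is trivial on $K$, so its residue field contains $K$. Since $g$ and $h$ are generating, each has an entry of negative value. In particular the restriction of $\nu$ to the fraction field of $A$ is non-trivial, and the residue field $\kappa$ of this restriction has transcendence degree at most $\dim A-1$.

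Divide each of $g$ and $h$ by one of its entries of least value, and take residues. This gives non-zero vectors $\bar g,\bar h\in\kappa^p$. As the entries of $\mu_i$ have non-negative values, $\ell_j(\bar g)=0$ for $j<i$ and $\ell_j(\bar h)=0$ for $j>i$. Lemma \ref{defect} yields $p-1\leq\df(\Lambda/\kappa)\leq\dim A-1$, a contradiction.

Let $\cf_i$ be the conductor of $P_i\subseteq A_K$ and put $\bb=\cf_1\cdots\cf_p$.

\emph{Proof of (1).} Suppose that $\xi\in V(\cf_i)$. The fibre of $\Spec A_K\to\Spec P_i$ through $\xi$ has length at least $2$, and it lies in the affine space $\A^m_\Omega$ above the point $\xi|_S$. So it contains a second point $\eta$, or it has a non-zero tangent vector $\eta$ at $\xi$. In both cases $\eta\in\Omega^m$. Let $F$ be the field generated over $k(\xi)$ by the coordinates of $\eta$.

Let $\bar g\in F^p$ be $g(\eta)-g(\xi)$ in the first case, and the derivative of $g$ along $\eta$ in the second. Define $\bar h$ in the same way. These vectors are non-zero because $g$ and $h$ are generating, and again $\ell_j(\bar g)=0$ for $j<i$ and $\ell_j(\bar h)=0$ for $j>i$. Hence $\df(\Lambda/F)\geq p-1$, and $\df(\Lambda/k(\xi))\geq p-1-m=n-1$. By Lemma \ref{defect} (1), it follows that $\trdeg_KK(\xi)\leq\dim A-(n-1)$, which gives the bound on the height.

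\emph{Proof of (2).} Since $a_j\in\cf_i$, there are polynomials $F_{ij}$ over $S_K$ with $a_j\,\ell_i(g-h)=F_{ij}(\mu_i)$. Let $\sigma_i$ be the shear
\[
z_i\longmapsto z_i+w^{-1}\sum_jc_j\,F_{ij}(z_1,\ldots,z_{i-1},z_{i+1},\ldots,z_p).
\]
At $w=a$, it changes the $i$-th entry of the row $(\ell_1(g),\ldots,\ell_{i-1}(g),\ell_i(h),\ldots,\ell_p(h))$ into $\ell_i(g)$. So $\Phi=\Lambda^{-1}\circ\sigma_p\circ\cdots\circ\sigma_1\circ\Lambda$ has the required property.
\end{proof}

\begin{rema}
If $S=k$ and $n\geq m+2$, then $\bb$ is the unit ideal, and we recover the classical bound $p\geq2m+2$.
\end{rema}

\section{Rectifying with two extra coordinates}\label{stabilisation}

In this section, $R$ is either $k$ or a ring obtained from the polynomial ring $k[u]$ by inverting one non-zero element. The second case is needed in Section \ref{unstable}.

\begin{theo}\label{stable}
Let $g$ be a generating row of $R[y_1,\ldots,y_m]$ over $R$, of length $p=m+n$ with $n\geq3$.
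\begin{enumerate}
\item The row $(g,0,0)$ is rectifiable.
\item If $m\leq2n-5$, then the row $(g,0)$ is rectifiable.
\end{enumerate}
\end{theo}

The first subsection sets up a construction common to both statements, and the next two prove them.

\subsection{The homotopy is locally induced by automorphisms}

We may assume that $g(0)=0$. Put $S=R[t]$ and $A=S[y_1,\ldots,y_m]$, so that $\dim A\leq m+2<p$. The rows $g_t$ and $(y,0)$ generate $A$ over $S$.

Let $M=m+4$, let $\Lambda_1,\ldots,\Lambda_M$ be $p\times p$ matrices whose entries are distinct indeterminates, and let $K$ be the field they generate over $k$. By Lemma \ref{special}, it suffices to rectify over $R_K$. Proposition \ref{chain}, applied to our two rows and to each $\Lambda_i$, gives ideals $\bb_1,\ldots,\bb_M$ of $A_K$ of height at least $2$.

Apply Lemma \ref{monic} to their product. We obtain variables $x=y-\gamma(t)$, where $\gamma(t)=(t^{N_1},\ldots,t^{N_m})$, such that with
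\[
B=R_K[x_1,\ldots,x_m],\qquad A_K=B[t],
\]
each $\bb_i$ contains a polynomial that is monic in $t$. This change of variables is defined over $k$, so $A=R[x][t]$. Put
\[
\af_i=\bb_i\cap B,
\]
and let $E(t)\in B[t]^p$ be the row $g_t$ written in the new variables. It generates $B[t]$ over $R_K[t]$. By Lemma \ref{alexander}, the row $E(0)$ is rectifiable. The row $E(1)=g(x+\gamma(1))$ is $g$ up to a change of variables. So our task is to pass from $E(0)$ to $E(1)$.

For a geometric point $\xi$ of $\Spec B$, let $k(\xi)$ be the field generated by $\xi(R[x])$. It has transcendence degree at most $m+\dim R\leq m+1$ over $k$.

\begin{lem}\label{moving}
Every geometric point $\xi$ of $V(\af_i)$ satisfies $\df(\Lambda_i/k(\xi))\geq n-2$.
\end{lem}

\begin{proof}
Since $\bb_i$ contains a monic polynomial, $B[t]/\bb_i$ is finite over its subring $B/\af_i$. Hence $\xi$ lifts to a geometric point $\xi'$ of $V(\bb_i)$. The field $k(\xi')$ is generated over $k(\xi)$ by the single element $\xi'(t)$. The claim follows from Proposition \ref{chain} (1) and Lemma \ref{defect} (2).
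\end{proof}

\begin{lem}\label{flow}
Let $W\subseteq\af_i$ be a finite-dimensional $K$-vector space. There is an integer $N_0\geq1$ such that for every $N\geq N_0$ and every $a\in W$, some $\Psi(w,t,s)\in\GA_p(R_K[w,t,s])$ satisfies
\[
\Psi(a,t,s)\bigl(E(t)\bigr)=E(t+a^Ns)\quad\text{in }B[t,s]^p.
\]
\end{lem}

\begin{proof}
We may assume that $W\neq0$. Let $a_1,\ldots,a_r$ be a basis of $W$ and let $\mathbf a=\sum c_ja_j\in B[c]$ be its generic element. Compose the automorphism of Proposition \ref{chain} (2) with the translation that sends $(x,0)$ to $(y,0)=(x+\gamma(t),0)$. This gives $\Phi(t)\in\GA_p(R_K[c,w^{\pm1}][t])$ with
\[
\Phi(t)|_{w=\mathbf a}\,(x,0)=E(t).
\]
Neither $\mathbf a$ nor $x$ involves $t$, so we may replace $t$ by $t+\mathbf a^Ns$ in this identity. Consequently $\Psi=\Phi(t+w^Ns)\circ\Phi(t)^{-1}$, evaluated at $w=\mathbf a$, sends $E(t)$ to $E(t+\mathbf a^Ns)$.

By Lemma \ref{quillen}, applied to the domain $R_K[c,w]$, there is $N_0$ such that $\Psi$ is an automorphism over $R_K[c,w,t,s]$ for all $N\geq N_0$. The identity just obtained then holds in $B[c,t,s]^p$. It remains to specialise $c$ to the coordinates of $a$.
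\end{proof}

\subsection{Two extra coordinates suffice}

We now let the time vary from point to point. For $b\in B$, put
\[
E_b=\bigl(E(b),\,b,\,0\bigr)\in B^{p+2}.
\]
The row $(E(b),b)$ generates $B$ over $R_K$. Indeed, $(E(t),t)$ generates $B[t]$ over $R_K$, and evaluation at $t=b$ is surjective.

\begin{lem}\label{step}
Let $N$ and $a$ be as in Lemma \ref{flow}. Then $E_b\sim E_{b+\lambda a^N}$ over $R_K$ for all $b\in B$ and $\lambda\in K$.
\end{lem}

\begin{proof}
Put $b'=b+\lambda a^N$. The formula
\[
(z,t,w)\longmapsto\bigl(\Psi(w,t,\lambda)(z),\;t+\lambda w^N,\;w\bigr)
\]
defines an element of $\GA_{p+2}(R_K)$. By Lemma \ref{flow}, evaluated at $t=b$ and $s=\lambda$, it sends $(E(b),b,a)$ to $(E(b'),b',a)$. By \eqref{spare}, these two rows are equivalent to $E_b$ and $E_{b'}$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable} (1)]
If a geometric point $\xi$ belonged to all the $V(\af_i)$, Lemmas \ref{defect} and \ref{moving} would give
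\[
m+1\geq\trdeg_kk(\xi)\geq\sum_{i=1}^M\df(\Lambda_i/k(\xi))\geq M(n-2)\geq m+4.
\]
Hence there are $a_i\in\af_i$ with $a_1+\cdots+a_M=1$. Let $V$ be the $K$-span of the monomials of degree $M-1$ in the $a_i$. It contains $1=(\sum a_i)^{M-1}$. Put $W_i=a_iV\subseteq\af_i$, and choose $N_0$ as in Lemma \ref{flow} for all the $W_i$ at once.

We claim that for some $N\geq N_0$, the element $1$ is a $K$-linear combination of $N$-th powers of elements of $W_1\cup\cdots\cup W_M$. In positive characteristic, let $N$ be a large power of the characteristic; then $1=\sum a_i^N$. In characteristic zero, let $N=N_0$ and expand $1=(\sum a_i)^{MN}$. Each monomial is the product of some $a_i^N$ and of a monomial of degree $(M-1)N$, so it is a product of $N$ elements of $W_i$. By polarisation, such a product is a rational linear combination of $N$-th powers of elements of $W_i$. This proves the claim.

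Applying Lemma \ref{step} to each term of the linear combination in turn, we get $E_0\sim E_1$. The row $E_0$ is rectifiable, and $E_1$ is a translate of $(E(1),0,0)$. So $(g,0,0)$ is rectifiable.
\end{proof}

\begin{cor}
Let $f:\A^d_k\to\A^q_k$ be a closed embedding.
\begin{enumerate}
\item The embedding $(f,0,0,0,0)$ in $\A^{q+4}_k$ is rectifiable.
\item If $q\geq d+5$, then $f$ is rectifiable if and only if two members of some coordinate system of $\A^q_k$ vanish on its image.
\end{enumerate}
\end{cor}

\begin{proof}
If $q=d$, then $f$ is an automorphism. If $q>d$, apply Theorem \ref{stable} (1) to $(f,0,0)$. This gives (1). In (2), the condition says that $f\sim(g,0,0)$ with $g$ generating of length $q-2\geq d+3$.
\end{proof}

\subsection{One extra coordinate suffices in high codimension}

If the partition of unity has only two terms, then the time is a polynomial in the function being inverted, and a single coordinate can hold both.

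\begin{proof}[Proof of Theorem \ref{stable} (2)]
The proof has two steps.

(1) \emph{There are non-zero comaximal elements $e,e'\in R_K$ with $e\in\af_1+\af_2$ and $e'\in\af_3+\af_4$.} Let $\xi$ be a geometric point of $V(\af_1+\af_2)$. By Lemma \ref{moving} and the hypothesis on $m$,
\[
\df\bigl((\Lambda_1,\Lambda_2)/k(\xi)\bigr)\geq2(n-2)\geq m+1.
\]
By Lemma \ref{defect} (1), the field $k(\xi)$ has transcendence degree exactly $m+1$ over $k$, and its elements are algebraic over $k(\Lambda_1,\Lambda_2)$. The same holds for $\af_3+\af_4$ and $k(\Lambda_3,\Lambda_4)$.

If $R=k$, no such point exists, and we take $e=e'=1$. Otherwise $B/(\af_1+\af_2)$ is finite-dimensional over $K$, and we let $e\neq0$ generate $R_K\cap(\af_1+\af_2)$. The zeros of $e$ in $\Spec R_K$ are given by the values $\xi(u)$, which are transcendental over $k$ and algebraic over $k(\Lambda_1,\Lambda_2)$. Define $e'$ in the same way. An element algebraic over both $k(\Lambda_1,\Lambda_2)$ and $k(\Lambda_3,\Lambda_4)$ is algebraic over $k$, so $e$ and $e'$ have no common zero.

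(2) \emph{The row $(g,0)$ is rectifiable over $R'=R_K[1/e]$.} Write $e=a_1+a_2$ with $a_i\in\af_i$. Let $\Psi_1$ and $\Psi_2$ be given by Lemma \ref{flow} for $a_1$ and $a_2$, with a common exponent $N$. Since $e$ is a unit of $R'$, there are $s_1,s_2\in R'[w]$ with
\[
w^Ns_1+(e-w)^Ns_2=1.
\]
Put
\[
\Theta(w)=\Psi_2\bigl(e-w,\,w^Ns_1,\,s_2\bigr)\circ\Psi_1\bigl(w,\,0,\,s_1\bigr)\in\GA_p(R'[w]).
\]
At $w=a_1$, the factor $\Psi_1$ sends $E(0)$ to $E(a_1^Ns_1(a_1))$, and the factor $\Psi_2$ sends this row to $E(1)$. Using \eqref{spare} and the automorphism $(z,w)\mapsto(\Theta(w)(z),w)$, we obtain
\[
(E(0),0)\sim(E(0),a_1)\sim(E(1),a_1)\sim(E(1),0)
\]
over $R'$, as required.

The same argument applies to $e'$. By Proposition \ref{locglob}, the row $(g,0)$ is rectifiable over $R_K$, hence over $R$.
\end{proof}

\section{Rectifying without extra coordinates}\label{unstable}

In this section, $k$ has characteristic zero.

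\begin{theo}\label{main}
Let $d\geq1$ and $n$ be integers with $d\leq2n-6$, and put $q=d+n$. Then every generating row $f$ of length $q$ of $A=k[y_1,\ldots,y_d]$ is rectifiable.
\end{theo}

Note that $n\geq4$. We put $X=\Spec A$ and $r=d-n+3$.

\subsection{Forgetting three entries creates a smooth double locus}

\begin{lem}\label{double}
After replacing $k$ by a finitely generated purely transcendental extension and $f$ by an equivalent row, the subalgebra $P=k[f_4,\ldots,f_q]$ has the following properties.
\begin{enumerate}
\item The morphism $\pi:X\to\Spec P$ is finite.
\item The points of $\Spec P$ whose fibres have length at least $3$ form a finite set $T$ of closed points, and these fibres are geometrically reduced.
\item Let $\cf$ be the conductor of $P\subseteq A$. Outside $\pi^{-1}(T)$, the scheme $\Sigma=\Spec A/\cf$ is empty or smooth of pure dimension $r$.
\end{enumerate}
\end{lem}

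\begin{proof}
For $4\leq i\leq q$, let $Q_i$ be the generic polynomial of degree at most $2$ in three variables. Let $\Lambda$ be the family of all their coefficients, let $K=k(\Lambda)$, and put
\[
f_i'=f_i+Q_i(f_1,f_2,f_3),\qquad P=K[f_4',\ldots,f_q']\subseteq A_K.
\]
The row $(f_1,f_2,f_3,f_4',\ldots,f_q')$ is equivalent to $f$ over $K$. We show that it has the three properties.

(1) Suppose that a valuation is non-negative on $P$ but not on $A_K$. Then one of $f_1,f_2,f_3$ has negative value, and the residue field $\kappa$ of the restriction to $k(y)$ has transcendence degree at most $d-1$. Fix $i\geq4$. Among $f_i$ and the monomials of degree at most $2$ in $f_1,f_2,f_3$, choose an element of least value. Dividing $f_i'$ by it and taking residues gives a non-trivial affine-linear equation over $\kappa$ satisfied by the coefficients of $Q_i$. Hence $q-3\leq\df(\Lambda/\kappa)\leq d-1$, which is false.

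(2) Let $\zeta\subseteq\A^d_\Omega$ be a subscheme of length $3$ of a geometric fibre. It is of one of four types: three points, a point and a double point, a curvilinear triple point, or the first neighbourhood of a point in a plane. These depend on $3d$, $3d-1$, $3d-2$ and $3d-4$ parameters respectively. So $\zeta$ is defined over a field $F$ with $\trdeg_kF\leq3d$, and the inequality is strict unless $\zeta$ is reduced.

The $f_i'$ are constant on $\zeta$, so $f_1,f_2,f_3$ generate the three-dimensional algebra $\mathcal O(\zeta)$. Their monomials of degree at most $2$ therefore span it. It follows that the constancy of $f_i'$ on $\zeta$ imposes two independent affine-linear equations over $F$ on the coefficients of $Q_i$. Thus
\[
\df(\Lambda/F)\geq2(q-3)\geq3d.
\]
By Lemma \ref{defect} (1), the scheme $\zeta$ is reduced and its points are algebraic over $K$. A non-reduced finite scheme of length at least $3$ over $\Omega$ has a non-reduced subscheme of length $3$. So all geometric fibres of length at least $3$ are reduced, and they lie over closed points. As $T$ is closed, it is finite.

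(3) We identify $\Sigma$ with the usual double point scheme; compare \cite[\S9.3]{Ful}. Let $I$ be the ideal of the diagonal of $X\times X$. It is generated by a regular sequence, so $Y=\Proj\Sym I$ is the blow-up of the diagonal, which is smooth of dimension $2d$. Each $a\in A$ gives a section $\delta a=a\otimes1-1\otimes a$ of $\mathcal O_Y(1)$. The sections given by a generating row generate $I$, so they have no common zero.

Let $\Sigma'\subseteq Y_K$ be the zero scheme of $\delta f_4',\ldots,\delta f_q'$. It lies in the open subset $U$ where $\delta f_1,\delta f_2,\delta f_3$ do not all vanish. Regard $\Lambda$ as a system of coordinates on an affine space $\A^\Lambda$. Over $U$, the equations $\delta f_i'=0$ define an affine subbundle of codimension $q-3$ in $U\times\A^\Lambda$. This subbundle is smooth, and $\Sigma'$ is the generic fibre of its projection to $\A^\Lambda$. Since the characteristic is zero, $\Sigma'$ is empty or smooth over $K$ of pure dimension $2d-(q-3)=r$.

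From now on we write $k$ for $K$ and $A$ for $A_K$. We have $\Sigma'=\Proj\Sym N$, where
\[
N=I/(\delta f_4',\ldots,\delta f_q')=\ker(A\otimes_PA\to A).
\]
As a module over the first factor $A$, this kernel is isomorphic to $A\otimes_P(A/P)$. Locally on $\Spec P\setminus T$, the module $A/P$ is cyclic, hence isomorphic to $P/\cf$. There, $N$ is isomorphic to $A/\cf$ as an $A$-module. If $\mu$ is a generator, then $\Sigma'$ is the spectrum of $(A\otimes_kA)/\Ann\mu$, and the map $A/\cf\to(A\otimes_kA)/\Ann\mu\cong N$ is bijective. So the first projection identifies $\Sigma'$ with $\Sigma$ over the complement of $T$.
\end{proof}

\subsection{Source and target have a common coordinate}

By Lemma \ref{special}, we may assume that the conclusions of Lemma \ref{double} hold. Put $L=A/P$ and $D=\Spec P/\cf$. On $D\setminus T$, the module $L$ is invertible, and the classes of $f_1,f_2,f_3$ generate it: they form an $L$-twisted unimodular row of length three. We now modify the last entry of this row.

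\begin{prop}\label{coordinate}
After linear changes of the variables $y$ and of the entries $f_1,f_2,f_3$, there is an element $u\in y_1+k[y_2,\ldots,y_d]$ such that:
\begin{enumerate}
\item $f\sim(f_1,f_2,u,f_4,\ldots,f_q)$;
\item $(f_1,f_4,\ldots,f_q)$ generates $A[1/u]$ over $k[u,1/u]$;
\item $(f_2,f_4,\ldots,f_q)$ generates $A[1/(1-u)]$ over $k[u,1/(1-u)]$.
\end{enumerate}
\end{prop}

\begin{proof}
The proof has three steps.

\emph{Step 1: a small subscheme of $X$.} Choose a closed point on each irreducible component of $D$, and add the points of $T$. Over each of these finitely many points, the geometric fibre of $\pi$ is reduced or of length $2$, and its algebra is generated by $f_1,f_2,f_3$. It is therefore generated by a general $k$-linear combination of them. After a linear change of these three entries, we may assume that $f_1$ generates each of these algebras, and that $f_2$ does too.

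For $i=1,2$, put $J_i=\Ann_P(A/P[f_i])$. The closed subset $V(J_i)$ of $D$ is disjoint from $T$ and contains no component of $D$, so it is empty or of dimension at most $r-1$. Put
\[
\zf=\cf+J_1J_2A,\qquad Z=\Spec A/\zf.
\]
Since $\cf\subseteq P$ and $J_iA\subseteq P[f_i]$, we have
\begin{equation}\label{zin}
\zf\subseteq P[f_1]\cap P[f_2].
\end{equation}

We claim that after a linear change of the variables $y$, the map
\begin{equation}\label{onto}
k[y_2,\ldots,y_d]\longrightarrow A/\zf
\end{equation}
is surjective. We may assume that $Z$ is not empty. It has dimension at most $r-1$. It is a closed subscheme of $\Sigma\setminus\pi^{-1}(T)$, so its tangent spaces have dimension at most $r$. Consider in $\mathbb P^{d-1}$ the directions of the secants of $Z_{\bar k}$, the directions of its tangent vectors, and its points at infinity. They lie in a closed subset of dimension at most
\[
2r-2=2d-2n+4\leq d-2.
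\]
Choose a $k$-rational direction outside this subset. The projection of $Z$ to $\A^{d-1}$ along this direction is finite, unramified and injective on geometric points. It is thus a closed embedding, which proves the claim.

\emph{Step 2: separating two subsets of $Z$.} For $i=1,2$, let
\[
C_i=\Supp_P\bigl(A/P[f_i,f_3]\bigr)\subseteq V(J_i).
\]
Over a point of $C_i$, the fibre of $\pi$ has length exactly $2$, and $f_i$ and $f_3$ are constant on it. Since $f_1,f_2,f_3$ generate $A$ over $P$, the closed sets $C_1$ and $C_2$ are disjoint.

Let $J\subseteq P$ be the radical ideal of $C_1\cup C_2$. All fibres of the module $L/JL$ over the reduced ring $P/J$ have dimension one, so this module is invertible. The class of $f_3$ vanishes in each fibre, so it is zero. In other words, $f_3\in P+JA$. By the Chinese remainder theorem, there is then $b\in P$ such that $f_3+b$ takes the value $0$ at every point of $\pi^{-1}(C_1)$ and the value $1$ at every point of $\pi^{-1}(C_2)$.

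\emph{Step 3: the coordinate.} By the surjectivity of \eqref{onto}, there is $u\in y_1+k[y_2,\ldots,y_d]$ with
\[
u\equiv f_3+b\pmod{\zf}.
\]
By \eqref{zin}, the difference $u-f_3$ lies in $P[f_1]\cap P[f_2]$. A shear therefore gives (1), and we have $P[f_i,u]=P[f_i,f_3]$ for $i=1,2$.

The sets $\pi^{-1}(C_1)$ and $\pi^{-1}(C_2)$ are contained in $Z$, so $u$ takes the values $0$ and $1$ on them respectively. Let $I_1=\Ann_P(A/P[f_1,u])$. Then $V(I_1A)=\pi^{-1}(C_1)$, so $u^N\in I_1A$ for some $N$, and
\[
u^NA\subseteq I_1A\subseteq P[f_1,u].
\]
This proves (2). The same argument with $1-u$ and $f_2$ proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be given by Proposition \ref{coordinate}. Then $A=k[u][y_2,\ldots,y_d]$ is a polynomial ring in $m=d-1$ variables over $k[u]$, and
\[
g=(f_1,f_2,f_4,\ldots,f_q)
\]
is a generating row of $A$ over $k[u]$.

Let $R$ be $k[u,1/u]$ or $k[u,1/(1-u)]$. By Proposition \ref{coordinate} and \eqref{spare}, the row $g$ is equivalent over $R$ to $(g',0)$, where $g'$ is a generating row of length $q-2=m+(n-1)$. We have
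\[
n-1\geq3\qquad\text{and}\qquad m=d-1\leq2n-7=2(n-1)-5.
\]
By Theorem \ref{stable} (2), the row $g$ is rectifiable over both rings $R$. By Proposition \ref{locglob}, it is rectifiable over $k[u]$.

An automorphism of $\A^{q-1}$ over $k[u]$ is an automorphism of $\A^q_k$ that fixes one coordinate. Hence, over $k$,
\[
f\sim(u,g)\sim(u,y_2,\ldots,y_d,0,\ldots,0).
\]
Since $(u,y_2,\ldots,y_d)$ is a system of variables of $A$, the row $f$ is rectifiable.
\end{proof}

\begin{thebibliography}{BCW77}

\bibitem[AM75]{AM} S.~S. Abhyankar and T.~T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. 276 (1975), 148--166.

\bibitem[BCW77]{BCW} H. Bass, E.~H. Connell and D.~L. Wright, \emph{Locally polynomial algebras are symmetric algebras}, Invent. Math. 38 (1977), 279--299.

\bibitem[BEW12]{BEW} J. Berson, A. van den Essen and D. Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. 230 (2012), 2176--2197.

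\bibitem[Cra86]{Cra} P.~C. Craighero, \emph{A result on $m$-flats in $\A^n_k$}, Rend. Sem. Mat. Univ. Padova 75 (1986), 39--46.

\bibitem[Das17]{Das} M.~K. Das, \emph{On two conjectures of Murthy}, arXiv:1710.04281.

\bibitem[Fas11]{Fas} J. Fasel, \emph{Some remarks on orbit sets of unimodular rows}, Comment. Math. Helv. 86 (2011), 13--39.

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Hae62]{Hae} A. Haefliger, \emph{Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. 37 (1962/63), 155--176.

\bibitem[Jel87]{Jel} Z. Jelonek, \emph{The extension of regular and rational embeddings}, Math. Ann. 277 (1987), 113--120.

\bibitem[Kal91]{Kal} S. Kaliman, \emph{Extensions of isomorphisms between affine algebraic subvarieties of $k^n$ to automorphisms of $k^n$}, Proc. Amer. Math. Soc. 113 (1991), 325--334.

\bibitem[Lam06]{Lam} T.~Y. Lam, \emph{Serre's problem on projective modules}, Springer, 2006.

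\bibitem[Ler22]{Ler} S. Lerbet, \emph{Motivic stable cohomotopy and unimodular rows}, arXiv preprint, June 2022.

\bibitem[Nag71]{Nag} M. Nagata, \emph{A theorem of Gutwirth}, J. Math. Kyoto Univ. 11 (1971), 149--154.

\bibitem[OAI26]{OAI} OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Qui76]{Qui} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. 36 (1976), 167--171.

\bibitem[Sha92]{Sha} A.~R. Shastri, \emph{Polynomial representations of knots}, T\^ohoku Math. J. 44 (1992), 11--17.

\bibitem[Smi89]{Smi} M.~K. Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra 58 (1989), 209--212.

\bibitem[Sri91]{Sri} V. Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. 289 (1991), 125--132.

\bibitem[Sus76]{Sus} A.~A. Suslin, \emph{Projective modules over polynomial rings are free}, Dokl. Akad. Nauk SSSR 229 (1976), 1063--1066.

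\bibitem[Suz74]{Suz} M. Suzuki, \emph{Propri\'et\'es topologiques des polyn\^omes de deux variables complexes, et automorphismes alg\'ebriques de l'espace $\mathbb C^2$}, J. Math. Soc. Japan 26 (1974), 241--257.

\bibitem[vdK89]{vdK} W. van der Kallen, \emph{A module structure on certain orbit sets of unimodular rows}, J. Pure Appl. Algebra 57 (1989), 281--316.

\end{thebibliography}

\end{document}
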